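\documentclass[]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\no}{\noindent}
\newcommand{\vv}{\vspace{2mm}}
\newcommand{\br}{\mathbb R}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bc}{\mathbb C}
\newcommand{\ech}{\mathcal H}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}

\title[Kontsevich's Formula is Irrational]{Kontsevich's Universal Formula for Deformation Quantization is Irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\no We prove that Kontsevich's $\star$-product cannot be written with rational weights, nor with weights in any one number field. We exhibit a polynomial Poisson bracket on $\br^8$, with integer coefficients, for which the coefficients of the $\star$-products of monomials generate an infinite extension of $\bq$. In particular Kontsevich's weights span an infinite dimensional vector space over $\bq$. This settles the strong and the weak rationality questions of Felder and Willwacher. We first show, with a Gram determinant, that no number field contains all the normalized single and double zeta values. We then isolate a two-parameter family of graphs inside the product, compute their weights, and recover from them every normalized double zeta value of even weight. We close with some open questions.
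\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\no{\bf Overview.} Kontsevich's formula \cite{Ko} quantizes every Poisson structure on $\br^d$ by a sum over graphs. Each graph carries a weight, which is an integral of angle forms over a configuration space. The early computations of these weights gave rational numbers. Kathotia \cite{Ka} found the Bernoulli numbers among them, and used this to identify the loop-free part of the product on the dual of a Lie algebra with the Campbell-Baker-Hausdorff (CBH) formula. The remaining part amounts to the Duflo map, so for a linear Poisson structure the whole product has rational coefficients (see \cite[Appendix]{FW}). One would like to know whether Kontsevich's formula, like the CBH formula which it extends, is defined over $\bq$.

\vv

\no Felder and Willwacher \cite{FW} put this in the form of three questions.
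\begin{enumerate}
\item[(Q1)] Is the weight of every graph rational? (The strong version.)
\item[(Q2)] Is the weight of every Lie graph rational? (The strong Lie version.)
\item[(Q3)] Is the universal $\star$-product rational? (The weak version.)
\end{enumerate}
They found a Lie graph whose weight is $\zeta(3)^2/\pi^6$ up to a rational factor and a rational summand. Banks, Panzer and Pym \cite{BPP} proved that all the weights are rational combinations of multiple zeta values of even weight, divided by the corresponding powers of $\pi$. They also saw $\zeta(3)^2/\pi^6$ survive in the product for the bracket $\{x,y\}=xy$. Ritland \cite{Ri} proved that the weights of a different formula, the one with the logarithmic propagator, span all normalized multiple zeta values.

\vv

\no These results give negative answers only under an unproved hypothesis, such as the irrationality of $\zeta(3)^2/\pi^6$. Indeed it is pointed out in \cite{BPP} that the known irrationality theorems do not exclude that every normalized multiple zeta value lies in $\bq[i]$. Question (Q3) has a further difficulty. The Jacobi identity can make a weight cancel from the product, and this is what happens to the graph of \cite{FW} in the linear case.

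\vv

\no In this paper we answer (Q1) and (Q3) in the negative, with no hypothesis. Write
$$\zeta(a,b)=\sum_{m>n\ge1}\frac1{m^an^b}\,,\qquad \tz(a)=\frac{\zeta(a)}{\pi^a}\,,\qquad \tz(a,b)=\frac{\zeta(a,b)}{\pi^{a+b}}\qquad(a\ge2,\ b\ge1).$$
Our main result is Theorem \ref{main}. {\em For the Poisson bracket \eqref{bracket1}--\eqref{bracket2} on $\br^8$, the field generated by the coefficients of Kontsevich's product of two monomials contains every $\tz(a,b)$ with $a+b$ even, and it has infinite degree over $\bq$.} The propagator throughout is the original, harmonic one.

\vv

\no{\bf Layout.} Section 1 recalls the formula and introduces the bracket.

\vv

\no Section 2 is arithmetic and involves no graphs. We prove there that the numbers $\tz(a)$ and $\tz(a,b)$ do not all lie in one number field.

\vv

\no In Section 3 we show that certain coefficients of the product are weights of single graphs, so that nothing can cancel. Section 4 computes these weights.

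\vv

\no Section 5 extracts the double zeta values, proves the main theorem, and lists some questions.

\vv

\no{\bf Note.} Several ideas are borrowed. We insert Bernoulli polynomials into a weight integral by means of Kathotia's chains, as is done in \cite{FW}. The small denominators of Section 2 come from the mechanism which Fischler \cite{Fi} used for odd zeta values. Hankel determinants are applied to odd zeta values in \cite{FLSZ}. The last step of Section 2 is a Gel'fond type argument with multiplicities, in the spirit of \cite{LR}. Our proof does not single out a graph with an irrational weight, and it does not settle (Q2).

\section{Deformation Quantization}

\subsection{The Formula}

\no Let $\ech$ be the upper half plane, and put
$$\phi(p,q)=\frac1{2\pi}\arg\frac{q-p}{q-\bar p}\in\br/\bz\,,\qquad \theta(p)=\phi(p,0)=\frac{\arg p}{\pi}\in(0,1).$$
A graph $\Gamma\in G_n$ has two {\em ground} vertices, placed at $0$ and $1$, and $n$ {\em aerial} vertices in $\ech$. Two edges leave each aerial vertex, forming a {\em wedge}. There are no double edges, and no edge returns to its own source. Given a Poisson structure $\alpha$ on $\br^d$, we label each edge by a coordinate. We place the corresponding coefficient of $\alpha$ at each aerial vertex and the functions $f,g$ on the ground, and we let each edge differentiate its target. The sum over all labellings is $B_{\Gamma,\alpha}(f,g)$. Kontsevich's product is
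\begin{equation}
f\star g=\sum_{n\ge0}\epsilon^n\sum_{\Gamma\in G_n}w_K(\Gamma)B_{\Gamma,\alpha}(f,g),\qquad
w_K(\Gamma)=\frac1{n!}\int\bigwedge_{p\to q}d\phi(p,q).
\end{equation}
The integrals converge absolutely. The usual conventions differ by rational factors, which will play no role.

\vv

\no Let $b_j(x)=B_j(x)/j!$, where $B_j$ is the $j$th Bernoulli polynomial. A {\em chain of length $j$ ending at $q$} consists of vertices $u_1\to u_2\to\dots\to u_j\to q$, each $u_i$ having its second edge on the ground vertex $0$. A {\em bridge} between $w$ and $z$ is a wedge with one foot on each.

\begin{lemma}\label{pieces}
Integrating out a chain of length $j$ ending at $q$ gives $\pm b_j(\theta(q))$. Integrating out a bridge between $w$ and $z$ gives $\pm\beta(w,z)$, where
$$\beta(w,z)=\tfrac1\pi\arg(w-\bar z)-\tfrac12 .$$
\end{lemma}

\begin{proof}
The first statement is proved in \cite[Section 4.4]{Ka}. For the second, put $a(u)=\frac1\pi\arg(u-\bar z)$ and $G(u)=\frac1{2\pi}\log\bigl|\frac{u-z}{u-\bar z}\bigr|$. As forms in $u$ we have $d\phi(u,z)=da+*dG$. The form $d\phi(u,w)$ is co-closed and $G$ vanishes on $\br\cup\{\infty\}$, so $\int *dG\wedge d\phi(u,w)=0$ by Green's formula. The form $d\phi(u,w)$ also vanishes along $\br$. In Stokes' theorem for $\int da\wedge d\phi(u,w)$ we are left with $\int_0^1\theta\,d\theta=\frac12$ from a large half circle, and $-a(w)$ from a small circle about $w$.
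\end{proof}

\subsection{Changes of Coordinates}

\no We need one consequence of the formality theorem. For a vector field $\xi$, let
$$D=\sum_{n\ge0}\frac{\epsilon^n}{n!}\,U_{n+1}(\xi,\alpha,\dots,\alpha),$$
where $U$ is the formality morphism. This is a differential operator, given by a sum over graphs with one ground vertex. Each graph has some wedges carrying $\alpha$, and one more aerial vertex $z$, which carries $\xi$ and has a single outgoing edge. Its weight is defined as before, with the ground vertex at $0$ and with $z=e^{i\pi x}$, $0<x<1$.

\vv

\no The tangent map of $U$ at $\alpha$ is a morphism of complexes \cite[Section 8.1]{Ko}. In other words, if $\star_\lambda$ is the product for $\alpha+\lambda[\alpha,\xi]$, then
\begin{equation}\label{tangent}
\frac{d}{d\lambda}\Big|_{\lambda=0}f\star_\lambda g=r\,\bigl(D(f\star_0g)-Df\star_0g-f\star_0Dg\bigr),
\end{equation}
where $r$ is a nonzero rational number depending only on the conventions.

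\subsection{The Example}

\no Take coordinates $h_1,e_1,h_2,e_2,y_1,y_2,m_1,m_2$ on $\br^8$. Let $\alpha_1$ be given by
\begin{equation}\label{bracket1}
\begin{gathered}
\{h_1,e_1\}=e_1,\qquad \{h_2,e_2\}=e_2,\qquad \{y_1,y_2\}=1,\\
\{h_1,m_1\}=e_1y_1^2,\qquad \{y_2,m_1\}=-2e_1y_1 ,
\end{gathered}
\end{equation}
all other brackets of coordinates being zero. Let $\alpha$ be given by \eqref{bracket1} together with
\begin{equation}\label{bracket2}
\begin{gathered}
\{h_1,m_2\}=e_1e_2y_1^2y_2^2,\qquad \{h_2,m_2\}=e_2m_1y_2^2,\qquad \{y_1,m_2\}=2e_2m_1y_2,\\
\{y_2,m_2\}=-2e_1e_2y_1y_2^2,\qquad \{m_1,m_2\}=4e_1e_2m_1y_1y_2 .
\end{gathered}
\end{equation}
The Jacobi identity is easy to see. Start from the first line of \eqref{bracket1}, with $m_1$ and $m_2$ central. Adding $e_1y_1^2$ to the coordinate $m_1$ produces $\alpha_1$. Adding
$$p=e_2m_1y_2^2$$
to the coordinate $m_2$ then produces $\alpha$. In particular $\alpha=\alpha_1\pm[\alpha_1,\xi]$ for $\xi=p\,\partial/\partial m_2$.

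\vv

\no From now on $\star$ is Kontsevich's product for $\alpha$. {\bf We denote by $K$ the subfield of $\br$ generated by the coefficients of the series $f\star g$, where $f$ and $g$ range over all monomials.}

\section{Double Zeta Values}

\subsection{Basic Set-up}

\no The goal of this section is the following theorem.

\begin{thm}\label{dio}
No number field contains all the numbers $\tz(a)$ and $\tz(a,b)$.
\end{thm}

\no Suppose that a number field $F\subset\br$ contains them all. We will construct integer polynomials which are too small near $\pi$.

\vv

\no For $v\in\br$ put
$$y=\sigma(v)=\frac1{1+e^{-v}}\in(0,1),\qquad L_k=\Li_k(-e^v)\quad(k\ge1).$$
Then $L_1=\log(1-y)$ and $dL_k/dv=L_{k-1}$ for $k\ge2$. The $L_k$ extend holomorphically to the $v$-plane slit along the two rays $\pm i[\pi,\infty)$.

\begin{lemma}\label{indep}
The functions $v^jL_k$ $(j\ge0,\ k\ge1)$ are linearly independent over $\bc(y)$.
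\end{lemma}

\begin{proof}
Suppose $\sum_kR_kL_k=0$ with $R_k\in\bc(e^v)[v]$. Let $v_0$ be an odd multiple of $\pi i$. Continuation around $v_0$ adds $-2\pi i\,(v-v_0)^{k-1}/(k-1)!$ to $L_k$. So $\sum_kR_k\,(v-v_0)^{k-1}/(k-1)!=0$ for infinitely many $v_0$, and every $R_k$ vanishes. Finally, $v$ is transcendental over $\bc(e^v)=\bc(y)$.
\end{proof}

\no Give $v$ the weight $1$ and $L_k$ the weight $k$. Let $\mathcal P_W$ be the $\bq$-span of the monomials $v^j$, $v^jL_k$, $v^jL_kL_l$ of weight at most $W$. We will study the moments
$$\mu_m(f)=\int_0^1y^mf\,dy,\qquad f\in\mathcal P_W .$$

\subsection{The First Moments}

\begin{lemma}\label{first}
For $f\in\mathcal P_W$, the number $\mu_0(f)$ is the value at $\pi$ of a polynomial in $F[T]$ of degree at most $W+1$.
\end{lemma}

\begin{proof}
We have $dy=\sigma'(v)\,dv$ and $\int e^{cv}\sigma'(v)\,dv=\pi c/\sin\pi c$, which settles the case $f=v^j$. For the other monomials we use
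\begin{equation}\label{fermi}
L_k=-\frac1{(k-1)!}\int_0^\infty r^{k-1}\sigma(v-r)\,dr .
\end{equation}
Put $\varphi_j(r)=\int v^j\sigma(v-r)\sigma'(v)\,dv$. Partial fractions in $e^v$ give
$$\sum_j\varphi_j(r)\frac{c^j}{j!}=\frac{\pi c}{\sin\pi c}\left(\frac{e^r(e^{cr}-1)}{c\,(e^r-1)^2}-\frac1{e^r-1}\right).$$
So $\varphi_j$ is a polynomial in $r$ and $\pi$ of total degree at most $j+1$, with coefficients in $\bq[e^{r},(e^r-1)^{-1}]$. It is smooth at $r=0$ and decays exponentially. By \eqref{fermi}, $\mu_0(v^jL_k)$ is a rational multiple of $\int_0^\infty r^{k-1}\varphi_j(r)\,dr$.

For $v^jL_kL_l$ we apply \eqref{fermi} twice and order the two variables, calling them $r$ and $r+s$. Since
$$\sigma(v-r)\,\sigma(v-r-s)=\frac{e^s\sigma(v-r-s)-\sigma(v-r)}{e^s-1}\,,$$
we obtain
\begin{equation}\label{double}
\mu_0(v^jL_kL_l)=\int_0^\infty\frac{ds}{e^s-1}\int_0^\infty R(r,s)\bigl(e^s\varphi_j(r+s)-\varphi_j(r)\bigr)\,dr ,
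\end{equation}
with $R\in\bq[r,s]$ of degree $k+l-2$.

We now use standard facts about the regularized iterated integrals of $dz/z$ and $dz/(1-z)$ based at $0$ (see \cite{Br}). Call the length of such an integral its weight, and the number of forms $dz/(1-z)$ its depth. Let $\mathcal C_d$ be the module over $\bq[z^{\pm1},(1-z)^{-1}]$ spanned by those of depth at most $d$.
\begin{itemize}
\item $\mathcal C_d$ is stable under multiplication by $\log z$.
\item Every element of $\mathcal C_d$ has a primitive in $\mathcal C_{d+1}$, of weight at most one higher. This follows from partial fractions and integration by parts.
\item The expansion of an element of $\mathcal C_d$ at $0$ has rational coefficients. The coefficients of its expansion at $1$ are rational combinations of $1$ and of multiple zeta values of depth at most $d$ and of no higher weight.
\end{itemize}
A convergent integral is the difference of the constant terms of a primitive at the two ends. With $z=e^{-r}$, the function $\varphi_j$ lies in $\mathcal C_0[\pi]$. So, with $z=e^{-s}$, the inner integral in \eqref{double} is a sum of an element of $\mathcal C_1[\pi]$ and of single zeta values times elements of $\mathcal C_0[\pi]$. The outer integral is therefore a polynomial in $\pi$ and in single and double zeta values, of total weight at most $j+k+l+1$. The same holds for $\mu_0(v^jL_k)$, with weight at most $j+k+1$. The hypothesis on $F$ completes the proof.
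\end{proof}

\subsection{Denominators}

\no Treat $v$ and the $L_k$ as indeterminates. Let $\mathsf A$ be the derivation with $\mathsf Av=1$, $\mathsf AL_1=0$ and $\mathsf AL_k=L_{k-1}$ for $k\ge2$, and let $\mathsf B=\partial/\partial L_1$. Both lower the weight by one and have integer matrices. The essential point is that $\mathsf B^3=0$ on $\mathcal P_W$, however large $W$ may be.

\begin{lemma}\label{denom}
Let $M\ge W\ge2$. There is a positive integer $\delta$, with $\log\delta\le CM\log W$ for an absolute constant $C$, which has the following property. If $m<M$ and $f\in\mathcal P_W$ is a monomial, then $\mu_m(f)$ is a linear combination of the numbers $\mu_0(f')$, where $f'\in\mathcal P_W$ runs over the monomials. The coefficients lie in $\delta^{-1}\bz$ and have size $O_W(M^W)$.
\end{lemma}

\begin{proof}
We have $y(1-y)\,df/dy=\mathsf Af-y\,\mathsf Bf$. For $m\ge1$ the integral of $d\bigl(y^m(1-y)f\bigr)$ vanishes, and this says that $\mu_m\bigl((m+1+\mathsf B)f\bigr)=\mu_{m-1}\bigl((m+\mathsf A)f\bigr)$. Hence
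$$\mu_m(f)=\frac1{m+1}\,\mu_0(\mathsf C_1\cdots\mathsf C_mf),\qquad
\mathsf C_i=\Bigl(1+\frac{\mathsf A}i\Bigr)\Bigl(1-\frac{\mathsf B}{i+1}+\frac{\mathsf B^2}{(i+1)^2}\Bigr).$$
Expand the product. Only words of length at most $W$ in $\mathsf A$ and $\mathsf B$ survive, which gives the bound on the size. The denominator of each term is a product of at most $W+1$ integers between $1$ and $M$, in which no integer occurs more than three times. So it divides
$$\delta=\prod_{q\le M}p_q^{\,\min(W+1,\lfloor3M/q\rfloor)},$$
where $q$ runs over the prime powers and $p_q$ is the prime dividing $q$. By the estimates of Chebyshev and Mertens,
$$\log\delta\le(W+1)\sum_{q\le M/W}\log p_q+3M\sum_{M/W<q\le M}\frac{\log p_q}q=O(M\log W).\qedhere$$
\end{proof}

\subsection{A Small Determinant}

\no For a polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients.

\begin{prop}\label{small}
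There are constants $c,b>0$, depending only on $F$, with the following property. Let $N$ be a large integer, and put $\tau=cN^2/\log N$ and $\Lambda=b\log N$. For every $n\ge n_0(N)$ there is a nonzero $P\in\bz[T]$ such that, with $S=N^2n$,
$$\deg P\le4[F:\bq]NS,\qquad\|P\|\le e^{\Lambda nS},\qquad
\max_{|T-\pi|\le e^{-\tau n}}|P(T)|\le e^{-\tau nS/2}.$$
\end{prop}

\begin{proof}
Consider the $S$ functions
$$g=y^{n+i}(1-y)^n\,v^jL_k,\qquad 0\le i<n,\quad0\le j<N,\quad1\le k\le N .$$
By Lemma \ref{indep} their Gram matrix in $L^2(dy)$ is positive definite. Below, $C_N$ denotes constants independent of $n$, and $n$ is large in terms of $N$.

\vv

\no{\em Arithmetic.} Fix once and for all polynomials representing $\mu_0$ on the monomials of $\mathcal P_{4N-2}$, as in Lemma \ref{first}. Expand $(1-y)^{2n}$ and apply Lemma \ref{denom} with $M=6n$. We obtain a matrix $G(T)$, with entries in $F[T]$ of degree at most $4N$, such that $G(\pi)$ is the Gram matrix. All conjugates of the coefficients of its entries are at most $e^{2n}$ in absolute value. These coefficients become algebraic integers after multiplication by a positive integer $\delta'$ with $\log\delta'=O(n\log N)$. Let $P$ be the product of the $[F:\bq]$ conjugates of $\det(\delta'G(T))$. Then $P\in\bz[T]$, and $P\ne0$ because $\det G(\pi)>0$. The bounds on $\deg P$ and $\|P\|$ are clear, since $S!=e^{o(nS)}$. On the disc $|T|\le4$, each conjugate of $\det(\delta'G(T))$ is at most $e^{O(nS\log N)}$.

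\vv

\no{\em Approximation.} We claim that all the $g$ lie within $C_Ne^{-\tau n}$ of one subspace $\mathcal U\subset L^2(dy)$ of dimension at most $S/4$.

For $|v|\ge\tau$ we have $y(1-y)\le e^{-\tau}$, so there we may approximate by zero. Let
$$\Omega=\{|\operatorname{Im}v|\le2\}\cup\{|\operatorname{Re}v|\ge1\}.$$
The $L_k$ are holomorphic on $\Omega$, and $|y|,|1-y|\le2$ on $\Omega$. Cover $[-\tau,\tau]$ by the four unit intervals in $[-2,2]$ and by $O(\log\tau)$ intervals of the form $\pm[a,3a/2]$ with $a\ge2$. For each of these intervals, the concentric disc with three times its radius lies in $\Omega$, and $|g|\le C_N8^n$ on that disc. The first $\lceil\tau n\rceil+2n$ terms of the Taylor series in $v$ therefore approximate $g$ on the interval within $C_Ne^{-\tau n}$. Let $\mathcal U$ be the corresponding space of piecewise polynomials. Its dimension is $O(\tau n\log\tau)$, which is at most $S/4$ if $c$ is small. This proves the claim.

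\vv

\no{\em Conclusion.} Let $G_0$ be the Gram matrix of the orthogonal projections of the $g$ to $\mathcal U$. It has rank at most $S/4$, and entries at most $C_N$. If $|T-\pi|\le e^{-\tau n}$, the entries of $G(T)-G_0$ are at most $e^{(4-\tau)n}$. Expand $\det G(T)$ by multilinearity in the columns. A nonzero term takes at least $3S/4$ of its columns from $G(T)-G_0$. Hence
$$|\det G(T)|\le2^S\,S!\,C_N^S\,e^{3(4-\tau)nS/4}\le e^{(4-3\tau/4)nS}.$$
The factor $\delta'^S$ and the other conjugates contribute $e^{O(nS\log N)}$. As $\tau/\log N\to\infty$, the last bound of the proposition holds for large $N$.
\end{proof}

\subsection{Proof of Theorem \ref{dio}}

\no Let $\mathrm M(\eta)$ be the Mahler measure of the minimal polynomial over $\bz$ of an algebraic number $\eta$. We use two classical results (see \cite{Bu}).
\begin{itemize}
\item {\em Wirsing's theorem} \cite{Wi}, in a weak form. For a real transcendental number $x$ and an integer $\nu\ge1$, there are algebraic numbers $\eta$ of degree at most $\nu$, with $\mathrm M(\eta)$ arbitrarily large, such that $|x-\eta|\le\mathrm M(\eta)^{-\nu/2}$.
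\item {\em Liouville's inequality.} If $R\in\bz[T]$, $\deg\eta\le\nu$ and $R(\eta)\ne0$, then $|R(\eta)|\ge\|R\|^{1-\nu}\,\mathrm M(\eta)^{-\deg R}$.
\end{itemize}

\no Fix a large $N$ and put $\nu=\lceil\tau/(8\Lambda)\rceil$. Choose $\eta$ as in Wirsing's theorem for $x=\pi$, with $h=\log\mathrm M(\eta)$ very large. Put $n=\lfloor h/(32\Lambda)\rfloor$ and take $P$ from Proposition \ref{small}. Then
$$32\Lambda n\le h\le64\Lambda n,\qquad|\pi-\eta|\le e^{-2\tau n}\le\tfrac12e^{-\tau n}.$$
Let $m\ge0$ be the multiplicity of $\eta$ as a root of $P$. The Mahler measure is multiplicative, so $\mathrm M(\eta)^m\le\|P\|$, and $m\le S/32$. The polynomial $R=P^{(m)}/m!$ has integer coefficients and does not vanish at $\eta$. Also $\|R\|\le2^{\deg P}\|P\|\le e^{2\Lambda nS}$. Cauchy's inequality gives
$$|R(\eta)|\le(2e^{\tau n})^me^{-\tau nS/2}\le e^{-7\tau nS/16}.$$
Comparing with Liouville's inequality, we find
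$$\tfrac7{16}\tau nS\le2\Lambda nS(\nu-1)+4[F:\bq]NSh\le\tfrac14\tau nS+256[F:\bq]N\Lambda nS .$$
Thus $\tau=O(N\log N)$, with a constant depending only on $F$. Since $\tau=cN^2/\log N$, this is false for large $N$. \qed

\section{Isolating a Graph}

\subsection{One Ground Vertex}

\no Let $D$ be the operator of Section 1.2 for the Poisson structure $\alpha_1$ and the vector field $\xi=p\,\partial/\partial m_2$. We read off from \eqref{bracket1} the five types of wedge that can occur in $D$.

\begin{center}
\begin{tabular}{c|c|c}
type & coefficient & labels of the edges\\ \hline
$E_1$ & $e_1$ & $h_1,\ e_1$\\
$E_2$ & $e_2$ & $h_2,\ e_2$\\
$Y$ & $1$ & $y_1,\ y_2$\\
$W$ & $e_1y_1^2$ & $h_1,\ m_1$\\
$W'$ & $-2e_1y_1$ & $y_2,\ m_1$
\end{tabular}
\end{center}

\no The vertex $z$ has coefficient $p=e_2m_1y_2^2$ and one edge, labelled $m_2$. We will apply $D$ only to functions of $h_1,h_2,m_2$. Then edges labelled $h_1$, $h_2$ or $m_2$ must land on the ground, and edges labelled $y_2$ or $m_1$ must land on $z$. A wedge of type $W'$ would need a double edge, so this type does not occur.

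\begin{lemma}\label{gauge}
If $f$ is a monomial in $h_1$ and $h_2$, the coefficients of $D(fm_2)$ lie in $K$.
\end{lemma}

\begin{proof}
We apply \eqref{tangent} to $\alpha_1$, with $g=m_2$. Every wedge carrying $[\alpha_1,\xi]$ has an edge labelled $m_2$, and this edge can only land on $g$. So $f\star_\lambda m_2$ is an affine function of $\lambda$, equal to $fm_2$ at $\lambda=0$. The left side of \eqref{tangent} is therefore $\pm(f\star m_2-fm_2)$.

On the right side $Df=0$, because $f$ does not depend on $m_2$. In $D(m_2)$ no edge can be labelled $h_1$ or $h_2$, which excludes the types $E_1$, $E_2$ and $W$. An edge labelled $y_1$ then has nowhere to land, which excludes $Y$. So $D(m_2)=p$. Neither $f$ nor $p$ depends on $m_2$, so $f\star_0p=f\star p$. Altogether
$$D(fm_2)=f\star p\pm r^{-1}(f\star m_2-fm_2).\qedhere$$
\end{proof}

\subsection{The Graphs $\Gamma_{k,l}$}

\no For $k,l\ge0$ let $\Gamma_{k,l}$ be the following graph with one ground vertex.
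\begin{itemize}
\item The vertex $z$ has its edge on the ground.
\item A vertex $w$ has one edge on the ground and one on $z$.
\item There are two bridges between $w$ and $z$.
\item A chain of length $k$ ends at $z$, and a chain of length $l$ ends at $w$.
\end{itemize}
Write $z=e^{i\pi x}$ and $w=e^{\pi(\rho+it)}$, with $0<x,t<1$ and $\rho\in\br$. The two edges from $z$ and $w$ to the ground contribute $dx$ and $dt$. By Lemma \ref{pieces}, the weight of $\Gamma_{k,l}$ is a nonzero rational multiple of
\begin{equation}\label{Ikl}
I_{k,l}=\int_0^1\!\!\int_0^1b_k(x)\,b_l(t)\,\kappa(x,t)\,dt\,dx,\qquad
\kappa(x,t)=\int_\br\beta(w,z)^2\,\partial_\rho\phi(w,z)\,d\rho .
\end{equation}

\begin{prop}\label{inK}
$I_{k,l}\in K$ for all $k,l\ge0$.
\end{prop}

\begin{proof}
Evaluate $D(h_1^{l+1}h_2^km_2)$ at the point where $e_1=e_2=1$ and all the other coordinates vanish. By Lemma \ref{gauge} we get a series with coefficients in $K$. Let us list the graphs that contribute.

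The vertex $z$ must receive exactly one edge labelled $m_1$ and two labelled $y_2$. So there is exactly one wedge $w$ of type $W$, and there are exactly two of type $Y$. The edges labelled $y_1$ can only land on $w$, so the wedges of type $Y$ are bridges. The ground must receive $l+1$ edges labelled $h_1$ and $k$ labelled $h_2$. So there are $l$ wedges of type $E_1$ and $k$ of type $E_2$.

An edge labelled $e_1$ lands on $w$ or on a wedge of type $E_1$, and each of these receives at most one such edge. The wedges of type $E_1$ therefore form a chain ending at $w$, together with some cycles. A cycle of $j$ wedges has all its other edges on the ground vertex $0$. It contributes a form of degree $2j$, pulled back from the configurations of $j$ points modulo dilation. That space has dimension $2j-1$, so the form is zero. In the same way the wedges of type $E_2$ must form a single chain ending at $z$.

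Thus only $\Gamma_{k,l}$ contributes. Renumbering the vertices or reordering the edges does not change the product of a weight with its operator. The series is therefore a nonzero rational multiple of $I_{k,l}\,\epsilon^{k+l+3}$.
\end{proof}

\section{Weight Computation}

\subsection{The Kernel}

\no Put $s=x+t$ and $d=t-x$, and for $u\notin2\bz$ put
$$\Delta_u=\cosh\pi\rho-\cos\pi u,\qquad A_u(\rho)=-\frac12\int_0^\rho\frac{\sin\pi u}{\Delta_u}\,d\rho .$$
The function $A_u$ is odd in $\rho$, and odd and $2$-periodic in $u$. One checks that $\partial_uA_u=\sinh(\pi\rho)/(2\Delta_u)$. The numbers $n_u=-\int_\br dA_u$ are
$$n_s=1-s,\qquad n_d=\operatorname{sgn}d-d .$$
Along the ray on which $\rho$ varies, the differentials of $\frac1\pi\arg(w-\bar z)$ and $\frac1\pi\arg(w-z)$ are $dA_s$ and $dA_d$. Hence
$$\beta(w,z)=\tfrac d2+A_s,\qquad\partial_\rho\phi(w,z)\,d\rho=\tfrac12(dA_s+dA_d).$$
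The constant in the first formula is found by letting $\rho\to\infty$. By parity $\int A_s\,dA_d=0$. It follows that
\begin{equation}\label{kappaV}
\kappa=\tfrac12V+\kappa_0,\qquad V(x,t)=\int_\br A_s^2\,dA_d ,
\end{equation}
where $\kappa_0$ is a polynomial with rational coefficients on each side of the diagonal $t=x$.

\vv

\no The function $V$ is bounded. It is continuous across the diagonal, because $A_s^2=O(\rho^2)$. At $x=0$ and at $x=1$ we have $A_d=A_s$, so there $V$ is a rational polynomial in $t$.

\begin{prop}\label{kernel}
Off the diagonal,
\begin{equation}\label{dV}
\partial_xV=\cot(\pi x)\,E(x,t)-\tfrac14(1-s)^2 .
\end{equation}
Here $E$ is bounded and continuous on $(0,1)^2$. For fixed $t$ it tends to $0$ as $x\to0$ and as $x\to1$, and
\begin{equation}\label{dE}
\partial_xE=(x-\mathbf 1_{t<x})\cot\pi x+(1-s)\cot\pi s .
\end{equation}
\end{prop}

\begin{proof}
We have $\partial_x=\partial_s-\partial_d$, and we will use
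\begin{equation}\label{trig}
\sin\pi s+\sin\pi d=2\sin\pi t\cos\pi x,\qquad
\gamma:=\cos\pi s-\cos\pi d=-2\sin\pi t\sin\pi x .
\end{equation}
Let $J=\int_\br A_s\sinh(\pi\rho)\,(\Delta_s\Delta_d)^{-1}d\rho$. We differentiate $V$ under the integral sign, and in the second case we integrate by parts. This gives
$$\partial_sV=-\tfrac12J\sin\pi d,\qquad\partial_dV=\tfrac14(1-s)^2+\tfrac12J\sin\pi s .$$
So \eqref{dV} holds with $E=\gamma J/2$. Since $\Delta_d-\Delta_s=\gamma$,
$$E=\frac1{2\pi}\int_\br A_s\,d\log\frac{\Delta_s}{\Delta_d}=-\frac1{2\pi}\int_\br\log\frac{\Delta_s}{\Delta_d}\,dA_s .$$
As $x$ tends to $0$ or $1$, the ratio $\Delta_s/\Delta_d$ tends to $1$, and $E$ tends to $0$. Differentiating once more,
\begin{align*}
\partial_sE&=\frac14\int_\br\left(\frac{\sinh^2\pi\rho+\sin^2\pi s}{\Delta_s^2}-\frac{\sinh^2\pi\rho}{\Delta_s\Delta_d}\right)d\rho
=n_s\cot\pi s+\frac{n_s\sin\pi s-n_d\sin\pi d}{2\gamma}\,,\\
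\partial_dE&=-\frac14\int_\br\frac{\sin\pi s\,\sin\pi d}{\Delta_s\Delta_d}\,d\rho=\frac{n_d\sin\pi s-n_s\sin\pi d}{2\gamma}\,.
\end{align*}
Both integrals were evaluated by partial fractions in $\cosh\pi\rho$, using $\int_\br\sin(\pi u)\,\Delta_u^{-1}d\rho=2n_u$. Now subtract, and use \eqref{trig} together with $n_s-n_d=2(\mathbf 1_{t<x}-x)$. This proves \eqref{dE}.

Finally, put $\chi(u)=\int_0^uv\cot\pi v\,dv$ for $|u|<1$. Integrating \eqref{dE} from $x=0$ when $x<t$, and from $x=1$ when $x>t$, gives
$$E=\chi(\min(x,t))-\chi(1-\max(x,t))+\chi(1-x-t).$$
This is continuous. It is also bounded, since the logarithmic singularities cancel at the corners $(0,0)$ and $(1,1)$.
\end{proof}

\subsection{Clausen Functions}

\no For $j\ge1$ put
$$c_j(x)=\frac2{(2\pi)^j}\sum_{n\ge1}\frac{\cos\bigl(2\pi nx-\frac\pi2(j-1)\bigr)}{n^j}\,,$$
and put $c_0=-\cot\pi x$. Then $c_{j+1}'=c_j$ on $(0,1)$, and $c_1=-\frac1\pi\log(2\sin\pi x)$. For $j\ge2$ we have $c_j(0)=c_j(1)$. This value is $0$ for even $j$, and a rational multiple of $\tz(j)$ for odd $j$. We write $\bar c_j=c_j-c_j(0)$.

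\vv

\no The Fourier series $b_j(t)=-2(2\pi)^{-j}\sum_n n^{-j}\cos(2\pi nt-\frac\pi2j)$ shows that
\begin{equation}\label{hilbert}
\mathrm{p.v.}\!\int_0^1b_j(t)\cot\pi(x+t)\,dt=(-1)^jc_j(x)\qquad(j\ge1).
\end{equation}
For $j=0$ this integral is zero.

\begin{prop}\label{Phi}
Let $\Phi_l(x)=\int_0^1b_l(t)E(x,t)\,dt$, and let $Q_l=b_{l+1}-b_{l+1}(0)$.
\begin{enumerate}
\item For every $l\ge0$ and every $g\in\bq[x]$, we have $\int_0^1g\,c_0\Phi_l\,dx\in K$.
\item $\Phi_0=c_2$ and $\Phi_1=Q_1c_1-2\bar c_3$.
\item For $l\ge1$,
$$\Phi_l=(-1)^l(l+1)\,\bar c_{l+2}+\sum_{j=2}^{l+1}P_j\bar c_j+Q_lc_1+Z .$$
Here $P_j\in\bq[x]$, and $Z$ is a polynomial which vanishes at $0$ and $1$. The coefficients of $Z$ are rational combinations of the $\tz(j)$ with $j$ odd.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (2) and (3). By Proposition \ref{kernel}, $\Phi_l$ tends to $0$ at both ends of the interval, and
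$$\Phi_l'=\Bigl(\int_0^xb_l-x\int_0^1b_l\Bigr)c_0+\int_0^1\bigl(\tfrac12-x-b_1(t)\bigr)\,b_l(t)\cot\pi(x+t)\,dt .$$
For $l=0$, equation \eqref{hilbert} gives $\Phi_0'=c_1$. For $l\ge1$, the product $b_1b_l$ equals $(l+1)b_{l+1}$ plus a rational combination of $b_0,\dots,b_l$. Hence
$$\Phi_l'=Q_lc_0+(-1)^l(\tfrac12-x)\,c_l+(-1)^l(l+1)\,c_{l+1}+\sum_{j=1}^lr_jc_j,\qquad r_j\in\bq .$$
For $l=1$ we have $b_1^2=2b_2+\frac1{12}$, so $r_1=0$. The derivative of $Q_1c_1-2c_3$ then agrees with $\Phi_1'$, and (2) follows.

In general, $Q_lc_0$ has the primitive $\sum_{i=0}^{l+1}(-1)^iQ_l^{(i)}c_{i+1}$, and $(\frac12-x)c_l$ has the primitive $(\frac12-x)c_{l+1}+c_{l+2}$. So the coefficient of $c_{l+2}$ in $\Phi_l$ is $(-1)^l\bigl(-1+1+(l+1)\bigr)$. We replace each $c_j$ with $j\ge2$ by $\bar c_j+c_j(0)$, and we fix the constant of integration at $x=0$. This gives (3). The polynomial $Z$ vanishes at $0$ and $1$ because all the other terms do.

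For (1), let $V_l(x)=\int_0^1b_l(t)V(x,t)\,dt$. By Proposition \ref{inK} and \eqref{kappaV}, $\int_0^1gV_l\,dx\in K$ for every $g\in\bq[x]$. The function $V_l$ is continuous on $[0,1]$ and takes rational values at the ends. By \eqref{dV}, $V_l'+c_0\Phi_l$ is a rational polynomial. By (2) and (3), $c_0\Phi_l$ is integrable. An integration by parts now proves (1).
\end{proof}

\subsection{From Integrals to Sums}

\begin{lemma}\label{fourier}
Let $j\ge2$ and $k\ge1$. If $j+k$ is even, then
\begin{equation}\label{f1}
\int_0^1b_k\,c_0\bar c_j\,dx=\pm\frac2{(2\pi)^{j+k}}\bigl(2\zeta(j,k)+\zeta(j+k)\bigr),
\end{equation}
and for $j=3$ the sign is $(-1)^{(k-1)/2}$. If $k$ is even, then
\begin{equation}\label{f2}
\int_0^1b_k\,c_1^2\,dx=(-1)^{k/2-1}\frac4{(2\pi)^{k+2}}\bigl(2\zeta(k+1,1)+\zeta(k+2)\bigr).
\end{equation}
For the opposite parities these integrals vanish, and for $k=0$ they are rational.
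\end{lemma}

\begin{proof}
We have
\begin{align*}
\cot\pi x\,\sin2\pi mx&=1+2\sum_{0<n<m}\cos2\pi nx+\cos2\pi mx,\\
\cot\pi x\,(1-\cos2\pi mx)&=2\sum_{0<n<m}\sin2\pi nx+\sin2\pi mx .
\end{align*}
These functions have $L^1$ norm $O(1+\log m)$, so we may divide by $m^j$ and sum. Thus $c_0\bar c_j$ has a cosine series for even $j$ and a sine series for odd $j$. Its $n$th coefficient is $\pm2(2\pi)^{-j}\bigl(n^{-j}+2\sum_{m>n}m^{-j}\bigr)$, with the minus sign for $j=3$. Its mean is rational.

Squaring the series for $c_1$ shows that $c_1^2$ has mean $\frac1{12}$. Its $n$th cosine coefficient is $\pi^{-2}n^{-1}\bigl(n^{-1}+2\sum_{m<n}m^{-1}\bigr)$. It remains to pair these series with the series for $b_k$.
\end{proof}

\section{Summing Up}

\subsection{The Main Theorem}

\begin{thm}\label{main}
Let $\star$ be Kontsevich's product for the Poisson bracket \eqref{bracket1}--\eqref{bracket2}. Let $K$ be the field generated by the coefficients of the products of two monomials. Then:
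\begin{enumerate}
\item $K$ contains $\tz(a)\tz(b)$ for all odd $a,b\ge3$;
\item $K$ contains $\tz(a,b)$ whenever $a+b$ is even;
\item $K$ has infinite degree over $\bq$.
\end{enumerate}
\end{thm}

\begin{cor}\label{corr}
No choice of weights in a number field reproduces Kontsevich's product on all Poisson structures. Kontsevich's weights span an infinite dimensional vector space over $\bq$. In particular the answer to both {\rm(Q1)} and {\rm(Q3)} is no.
\end{cor}

\begin{proof}[Proof of the corollary]
Our bracket has integer coefficients. So $K$ lies in the field generated by any system of weights which reproduces $\star$, and this gives the first statement. Up to factorials, the weights multiply when two graphs are joined along their ground vertices \cite[Section 4.2]{Ka}. Their span is therefore a subring of $\br$. If it had finite dimension, it would be a number field containing $K$.
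\end{proof}

\no The next two subsections prove the theorem.

\subsection{Products of Odd Zeta Values}

\no Proposition \ref{Phi} for $l=0$, together with \eqref{f1}, shows that
\begin{equation}\label{z2}
\tz(2,k)\in K\qquad\text{for all even }k\ge2 .
\end{equation}
We need two identities for even $w\ge4$. The first is Euler's formula
\begin{equation}\label{euler}
2\zeta(w-1,1)=(w-1)\zeta(w)-\sum_{a+b=w}\zeta(a)\zeta(b),
\end{equation}
where $a,b\ge2$. The second, with the same range of summation, is
\begin{equation}\label{partial}
2(w-3)\zeta(2,w-2)+4\zeta(3,w-3)=\sum_{a+b=w}(-1)^a(a-1)(b-1)\zeta(a)\zeta(b).
\end{equation}
To obtain \eqref{partial}, start from
$$\frac1{u^2v^2}=\frac1{(u+v)^2}\Bigl(\frac1{u^2}+\frac1{v^2}\Bigr)+\frac2{(u+v)^3}\Bigl(\frac1u+\frac1v\Bigr).$$
Put $u=m-T$ and $v=n+T$, sum over $m,n\ge1$, and compare the coefficients of $T^{w-4}$.

\vv

\no We show by induction on the even integer $w\ge6$ that $\tz(3)\tz(w-3)\in K$. This implies part (1) of the theorem, because
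$$\tz(a)\tz(b)=\bigl(\tz(3)\tz(a)\bigr)\bigl(\tz(3)\tz(b)\bigr)\big/\tz(3)^2 .$$
For the same reason, the induction hypothesis gives $\tz(a)\tz(b)\in K$ for odd $a,b\le w-5$. By \eqref{euler} and Lemma \ref{fourier}, it then gives $\int_0^1gc_1^2\,dx\in K$ for all $g\in\bq[x]$ of degree at most $w-3$.

\vv

\no Apply Proposition \ref{Phi} with $l=1$ and $g=b_{w-3}$. Since $c_0c_1=\frac12(c_1^2)'$ and $Q_1=\frac12(x^2-x)$, we obtain
$$\frac12\int_0^1(b_{w-3}Q_1)'\,c_1^2\,dx+2\int_0^1b_{w-3}\,c_0\bar c_3\,dx\ \in K .$$
The polynomial $(b_{w-3}Q_1)'$ equals $\binom{w-1}2b_{w-2}$ plus terms of degree at most $w-3$. The signs in \eqref{f1} and \eqref{f2} agree here, so
$$(w-1)(w-2)\,\tz(w-1,1)+4\,\tz(3,w-3)\in K .$$
Now substitute \eqref{euler} and \eqref{partial}. We may drop $\tz(2,w-2)$, by \eqref{z2}, and also the products of even zeta values, which give rational numbers. What remains is
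$$\sum_{\substack{a+b=w\\ a,b\ge3\ \text{odd}}}\left[\binom{w-1}2+(a-1)(b-1)\right]\tz(a)\tz(b)\ \in K .$$
The terms with $a,b\ge5$ lie in $K$ by induction. The others add up to a positive integer multiple of $\tz(3)\tz(w-3)$. This proves (1).

\subsection{Double Zeta Values of Even Weight}

\no By (1), $\tz(j)\in\tz(3)K$ for every odd $j\ge3$, and $\tz(3)^2\in K$. We prove by induction on $j\ge2$ that
\begin{equation}\label{ind}
\int_0^1g\,c_0\bar c_j\,dx\in K\qquad\text{for all }g\in\bq[x].
\end{equation}
For $j=2$ this is Proposition \ref{Phi} with $l=0$. For $j\ge3$ put $l=j-2$. Multiply the formula of Proposition \ref{Phi}(3) by $gc_0$ and integrate. The total lies in $K$, and we examine the terms other than the first.
\begin{itemize}
\item The terms containing $P_i\bar c_i$ with $i<j$ lie in $K$, by induction.
\item The term containing $Q_lc_1$ equals $-\frac12\int_0^1(gQ_l)'c_1^2\,dx$. It lies in $K$ by Lemma \ref{fourier}, \eqref{euler} and part (1).
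\item The polynomial $gZ$ has coefficients in $\tz(3)K$ and vanishes at $0$ and $1$. Repeated integration by parts writes $\int_0^1gZc_0\,dx$ as a combination of the values $c_i(0)$, $i\ge2$, with coefficients in $\tz(3)K$. These values lie in $\tz(3)K$ too, so the term lies in $K$.
\end{itemize}
The first term has the nonzero coefficient $(-1)^l(l+1)$, and \eqref{ind} follows. Taking $g=b_k$ and using \eqref{f1} proves part (2).

\vv

\no Finally, suppose that $a+b=w$ is odd. By a theorem going back to Euler (see \cite{BBG}), $\zeta(a,b)$ is then a rational combination of $\zeta(w)$ and of the products $\zeta(2i)\zeta(w-2i)$. So $\tz(a,b)\in\tz(3)K$. The field $K(\tz(3))$, which has degree at most $2$ over $K$, thus contains every $\tz(a)$ and every $\tz(a,b)$. By Theorem \ref{dio} it is not a number field. Hence neither is $K$, and Theorem \ref{main} is proved. \qed

\subsection{Epilogue}

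\no Our bracket has coefficients of degree at most one in suitable polynomial coordinates, and in those coordinates the product is built from the CBH, Duflo and Moyal formulae. So the irrational numbers come from the way Kontsevich's formula responds to a change of coordinates. The theorem is about the formula itself, and makes no claim about equivalence classes of $\star$-products. Several questions remain.

\begin{enumerate}
\item Is there a Lie graph with an irrational weight? This is (Q2). The graphs $\Gamma_{k,l}$ have several edges landing on one aerial vertex, so our argument does not apply. The same question is open for the tractable graphs of \cite{Ka}, which include the graph of \cite{FW}.
\item By \cite{BPP}, the weights lie in the field generated by the normalized multiple zeta values of even weight. We have recovered those of depth at most two. Do the weights generate the whole field? This would be the counterpart of Ritland's theorem \cite{Ri} for the harmonic propagator.
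\item Can one name a graph whose weight is irrational?
\item Is some weight transcendental? Corollary \ref{corr} still allows all the weights to be algebraic, provided that they generate an infinite extension of $\bq$.
\end{enumerate}

\end{document}
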